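\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dual}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{remarks}{Remarks}
\title{On the periodic free vibrations of nonlinear elastic bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a bounded compressible elastic body with traction-free boundary can vibrate periodically in time without forming shocks, for every isotropic stored energy with a stable stress-free state. The solutions are smooth rotating waves with $m$-fold symmetry. In three dimensions they bifurcate from rest whenever a normal mode of a solid of revolution travels more slowly than the Rayleigh wave. We show that such modes exist for flat spheroids and thin shells, and for all large $m$ when the rim of the body is sharply curved. We also treat the disc in two dimensions.
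\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We consider a homogeneous hyperelastic body of unit density on which no force acts. Its reference configuration is a smooth bounded connected open set $B\subset\RR^d$, $d\in\{2,3\}$, and the position $y(t,x)$ of the particle $x$ obeys
\begin{equation}\label{E}
\left\{\begin{array}{ll}
\partial_t^2y=\dv DW(\nabla y),& (t,x)\in\RR\times B,\\
DW(\nabla y)\,\nu=0,& (t,x)\in\RR\times\partial B.
\end{array}\right.
\end{equation}
Here $\nu$ is the outward normal. The stored energy $W$ is smooth near $SO(d)$, frame indifferent and isotropic, and the reference state is stress-free and linearly stable:
\begin{equation}\label{H}
\begin{gathered}
W(U_1FU_2)=W(F)\quad\forall\,U_1,U_2\in SO(d),\qquad W(I)=0,\quad DW(I)=0,\\
D^2W(I)H=2\mu\sym H+\lambda(\tr H)I,\qquad \mu>0,\quad d\lambda+2\mu>0.
\end{gathered}
\end{equation}

Smooth solutions exist locally in time \cite{SN}. Their global existence and their qualitative behavior are among the open problems discussed by Ball \cite{Ba}. In the whole space $\RR^3$, small waves may blow up according to John \cite{J}, while Agemi \cite{Ag} and Sideris \cite{Si} proved global existence under a null condition. Those proofs rely on dispersion, which a bounded body does not provide. For special scale-invariant energies there are global solutions in which the body expands without bound; see \cite{Si2,JL}.

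The linearized system behaves very differently: it has a complete family of normal modes, each of them periodic in time. The question addressed here is whether such free vibrations survive in the exact theory.
\begin{center}
\emph{Does \eqref{E} have smooth time-periodic solutions bifurcating from the normal modes?}
\end{center}
In one dimension the answer is negative for a genuinely nonlinear stress law. Keller and Ting \cite{KT} found that the perturbation series cannot be constructed, and small smooth vibrations do break down in finite time \cite{La,MM,KM}. In higher dimensions the usual proof of the Lyapunov center theorem meets two obstacles. The gaps between the linear frequencies tend to zero, which produces small divisors, and the nonlinearity contains derivatives of top order in both the equation and the boundary condition.

The known exact oscillations rest on a special structure, as for Knowles' radial motions of incompressible tubes \cite{Kn} or Carroll's circularly polarized waves in an unbounded medium \cite{Ca}. The closest earlier study seems to be that of Rabier and Oden \cite{RO}, on steady wave patterns branching off a hyperelastic cylinder that spins at a finite speed. We also mention the periodic sound waves of Temple and Young \cite{TY} in one-dimensional gas dynamics, where a nonconstant entropy prevents the shocks. To our knowledge, the question above has not been answered for any bounded body made of a general compressible material.

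We shall look for solutions among the rotating waves of a solid of revolution. Let $e^{\theta J}$ be the rotation of angle $\theta$ about the axis and set
$$
y(t,x)=x+e^{\Omega tJ}v\big(e^{-\Omega tJ}x\big).
$$
Each particle then stays near its rest position, while the pattern travels around the body with angular velocity $\Omega$. We denote by $R$ the largest distance from a point of $\overline B$ to the axis, and we call \emph{rim} any circle of $\partial B$ where this distance is attained. Our main result is the following; a more detailed version is given in Theorem \ref{T2}.

\begin{theorem}\label{T1}
Let $W$ satisfy \eqref{H}. There is an explicit number $\kappa_*\ge0$, depending only on $\lambda/\mu$, with the following property. Suppose that one of these conditions holds.
\begin{enumerate}
\item $B\subset\RR^3$ is a solid of revolution whose meridian has curvature $\kappa>\kappa_*/R$ at a rim, and $m$ is any sufficiently large integer.
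\item $B\subset\RR^3$ is an oblate spheroid with axis ratio at most $1/4$, and $m=2$.
\item $B\subset\RR^3$ is the inner shell of thickness $\delta$ along a given closed connected surface of revolution, $m$ is large and $\delta\le\delta_m$.
\item $B\subset\RR^2$ is a disc and $m$ is any sufficiently large integer.
\end{enumerate}
Then \eqref{E} has non-rigid, time-periodic, $m$-fold symmetric solutions $y\in C^\infty(\RR\times\overline B)$ of every sufficiently small amplitude. They bifurcate from $y=x$ at the frequency of a normal mode with azimuthal number $m$, and $y(t,\cdot)$ is an embedding for all $t$.
\end{theorem}

Let us explain why the two obstacles disappear. In a rotating wave the $j$-th harmonic in time has azimuthal number $jm$, so it interacts with only a small part of the spectrum. In fact the equation for $v$ is elliptic in $B$ when $\Omega R<\sqrt\mu$, and the boundary value problem is elliptic when $\Omega R$ is below the speed $c_R<\sqrt\mu$ of the Rayleigh surface wave. We can then bifurcate with respect to $\Omega$ in spaces with dihedral symmetry, as is done for rotating patches in \cite{Bu,HMV,HH}. The variational structure makes it unnecessary to know the multiplicity of the eigenvalue.

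It remains to find normal modes with $\Omega R<c_R$. For large $m$, a surface wave concentrated at the rim travels at the speed $c_R$ to leading order, so the matter is decided by the next term. We compute this term and prove, by an algebraic identity, that the coefficient of the meridian curvature is negative for every material.

\begin{remarks}\upshape
${\bf 1)}$ Nothing is assumed on the derivatives of $W$ of order three or more. The theorem therefore covers the materials for which small waves blow up in $\RR^3$.

\smallskip
${\bf 2)}$ The vibration does not have to be sustained by angular momentum. We also construct waves whose linear and angular momenta vanish. They are periodic up to a slow rigid rotation, and when $W$ is analytic there are arbitrarily small ones that are exactly periodic.

\smallskip
${\bf 3)}$ The bodies of case $(1)$ are dense among solids of revolution in the $C^{1+\alpha}$ topology, for each $\alpha<1$. Indeed, it suffices to add at a rim a bump of width $\delta$ and height $C\delta^2$, with $C$ large and $\delta\to0$. For $\lambda=\mu$ our formula gives $\kappa_*\approx36.8$.

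\smallskip
${\bf 4)}$ Every solid of revolution whose principal moments of inertia are not all equal has non-rigid periodic motions of a second kind; see Proposition \ref{slow}. These are slow precessions, whose frequency tends to zero with the strain.

\smallskip
${\bf 5)}$ Theorem \ref{T1} covers thin hollow balls, but neither the solid ball in $\RR^3$ nor bodies without an axis of symmetry. We make no claim on the stability of the waves or on the optimality of $\kappa_*$.
\end{remarks}

Section 2 collects the notation, and the equation of the rotating waves is derived in Section 3. Section 4 contains a bifurcation result, the computations on the Rayleigh wave and the elliptic theory. The slow precessions are constructed in Section 5. The general theorem is stated in Section 6. Its proof and the search for slow normal modes occupy Sections 7 to 9. The last section deals with the disc.

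\section{Notation}
\begin{itemize}
\item We rescale space and time so that $R=1$ and $\mu=1$. We set $\gamma=1/(\lambda+2)$. By \eqref{H} we have $0<\gamma<1$, and $\gamma<3/4$ if $d=3$.
\item In $\RR^3$ we put $Jx=(-x_2,x_1,0)$ and $Sx=(x_1,-x_2,x_3)$; in $\RR^2$ the last component is dropped. The body $B$ is invariant under all the rotations $e^{\theta J}$, and hence under $S$. Cylindrical coordinates are written $(r,\theta,x_3)$.
\item For a vector field $v$ on $B$ we define
$$
T_\theta v=e^{\theta J}v(e^{-\theta J}\cdot),\qquad \mathcal Sv=Sv(S\,\cdot),\qquad Lv=(\nabla v)Jx-Jv.
$$
\item The scalar product and the norm of $L^2(B)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. For $f$ on $B$ and $g$ on $\partial B$ we set $\dual{(f,g)}{h}=\int_Bf\cdot h+\int_{\partial B}g\cdot h$.
\item The linear strain, stress and energy form are
$$
e(h)=\sym\nabla h,\qquad \sigma(h)=2e(h)+\lambda(\dv h)I,\qquad Q(h,\tilde h)=\int_B\sigma(h):e(\tilde h).
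$$
The quantity $Q(h)=Q(h,h)$ is nonnegative. It vanishes exactly on the space $\mathcal R$ of fields $c+Ax$ with $A$ skew-symmetric.
\item The H\"older spaces $X=C^{5/2}(\overline B)$ and $Y=C^{1/2}(\overline B)\times C^{3/2}(\partial B)$ consist of $\RR^d$-valued fields.
\end{itemize}

\section{Preliminaries on the rotating waves}
\subsection{General facts}
The operator $L$ acts as $\partial_\theta$ on the cylindrical components of a field, and $\frac{d}{d\theta}T_\theta=-T_\theta L$. It commutes with $J$ and annihilates the fields $x$, $Jx$ and $e_3$. Since $Jx$ is divergence free and tangent to $\partial B$, the operator $L$ is skew-symmetric in $L^2(B)$, with no boundary term. Both $L$ and $J$ anticommute with $\mathcal S$.

By \eqref{H}, $W(F)$ depends only on the singular values of $F$. The elastic energy and the form $Q$ are therefore invariant under $T_\theta$ and $\mathcal S$.

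\begin{definition}
Let $m\geq2$. A field $v$ is $m$-fold symmetric if $T_{2\pi/m}v=v=\mathcal Sv$. A motion $y$ is non-rigid if $\nabla y^T\nabla y$ is not constant in time.
\end{definition}

We denote by $X_m$ the space of $m$-fold symmetric $v\in X$ with $\int_Bv=0$, and by $Y_m$ the space of $m$-fold symmetric pairs $(f,g)\in Y$ with $\int_Bf+\int_{\partial B}g=0$. The horizontal components of these integrals vanish automatically, by symmetry.

\begin{lemma}\label{rigid}
If $w\in X_m$ satisfies $Q(w)=\Lambda\|Lw\|^2$ for some $\Lambda$, and if $e(Lw)=0$, then $w=0$.
\end{lemma}
\begin{proof}
The elements of $\mathcal R$ fixed by $T_{2\pi/m}$ are spanned by $Jx$ and, when $d=3$, by $e_3$. The field $Lw$ is one of them, so $L^2w=0$ and $\|Lw\|^2=-\langle L^2w,w\rangle=0$. Hence $Q(w)=0$, and $w$ lies in the same span. The condition $\mathcal Sw=w$ removes $Jx$, and the zero mean removes $e_3$.
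\end{proof}

Let $V_m$ be the space of $H^1$ fields of the form
$$
v_1(r,x_3)\cos m\theta\;e_r+v_2(r,x_3)\sin m\theta\;e_\theta+v_3(r,x_3)\cos m\theta\;e_3,
$$
without $x_3$ and $e_3$ if $d=2$. On this space $L^2=-m^2$. A \emph{normal mode of order $m$ and angular velocity $\Omega_0>0$} is a nonzero $w\in V_m$ such that
\begin{equation}\label{mode}
-\dv\sigma(w)=m^2\Omega_0^2\,w\quad\hbox{in }B,\qquad\sigma(w)\nu=0\quad\hbox{on }\partial B.
\end{equation}
It is smooth, it belongs to $X_m$, and its frequency is $m\Omega_0$.

\subsection{Profile equation}
We allow for an additional rigid spin $\omega$ and consider
\begin{equation}\label{ans}
y(t,\cdot)=e^{\omega tJ}\,T_{\Omega t}\phi.
\end{equation}

\begin{proposition}\label{prof}
The motion \eqref{ans} solves \eqref{E} if and only if
\begin{equation}\label{P}
\dv DW(\nabla\phi)=(\Omega L-\omega J)^2\phi\quad\hbox{in }B,\qquad DW(\nabla\phi)\nu=0\quad\hbox{on }\partial B.
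\end{equation}
Moreover, the following holds for $\Omega\neq0$.
\begin{enumerate}
\item The motion is non-rigid if $\sym(\nabla\phi^T\nabla L\phi)\not\equiv0$.
\item It is periodic if $\omega/\Omega$ is rational. If $\omega=0$ and $\phi$ is $m$-fold symmetric, then $2\pi/(m\Omega)$ is a period.
\item If $\phi$ is $m$-fold symmetric, the linear momentum vanishes. The angular momentum then vanishes if and only if $\omega\|J\phi\|^2=\Omega\langle J\phi,L\phi\rangle$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $\partial_ty=e^{\omega tJ}T_{\Omega t}(\omega J-\Omega L)\phi$. Differentiating again and using the invariance of $W$ gives \eqref{P}. Since $J$ is skew-symmetric,
$$
\partial_t(\nabla y^T\nabla y)_{|t=0}=-2\Omega\sym(\nabla\phi^T\nabla L\phi),
$$
which proves $(1)$. The point $(2)$ is immediate. For $(3)$, both momenta are fixed by the rotation of angle $2\pi/m$, so only their axial components can be nonzero. These are $\langle(\omega J-\Omega L)\phi,e_3\rangle=0$ and $\langle(\omega J-\Omega L)\phi,J\phi\rangle$.
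\end{proof}

\section{Tools}
\subsection{Bifurcation for gradient maps}
The next statement is a version of the theorem of B\"ohme and Marino; see \cite{Bo} and \cite[Chapter 11]{Ra}. For a simple kernel it reduces to the Crandall--Rabinowitz theorem \cite{CR}. As we work outside the usual Hilbert space setting, we include the proof.

\begin{proposition}\label{bif}
Let $\mathcal X,\mathcal Y$ be Banach spaces with a continuous pairing $\dual{\cdot}{\cdot}$ on $\mathcal Y\times\mathcal X$. Let $F$ be a smooth map from a neighborhood of $(\Lambda_0,0)\in\RR\times\mathcal X$ to $\mathcal Y$, with $F(\Lambda,0)=0$. Assume the following.
\begin{enumerate}
\item $\dual{F(\Lambda,v)}{h}=E'(v)h-\Lambda K'(v)h$ for smooth functionals $E$ and $K$, with $K(0)=0$ and $K'(0)=0$.
\item The kernel $N$ of $\partial_vF(\Lambda_0,0)$ is nonzero and finite-dimensional, and the range is the annihilator of $N$.
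\item The form $K''(0)$ is positive definite on $N$.
\end{enumerate}
Let $\Sigma$ be the unit sphere of $N$ for this form. Then for every small $\varepsilon>0$ there is a zero of $F$ with
$$
\Lambda=\Lambda_0+O(\varepsilon),\qquad v=\varepsilon w_\varepsilon+O(\varepsilon^2),\qquad w_\varepsilon\in\Sigma.
$$
If $\dim N=1$ or if $F$ is analytic, there is a continuous arc of zeros with $v\neq0$ tending to $(\Lambda_0,0)$. Along it $v=w+o(\|w\|_{\mathcal X})$ with $w\in N$.
\end{proposition}
\begin{proof}
Put $\mathcal B=-\partial_\Lambda\partial_vF(\Lambda_0,0)$, so that $\dual{\mathcal Bh}{\tilde h}=K''(0)[h,\tilde h]$. By $(2)$ and $(3)$, the space $\mathcal BN$ is a complement of the range, and its annihilator $Z\subset\mathcal X$ is a complement of $N$. The implicit function theorem gives a smooth map $\Theta(\Lambda,w)\in Z$, defined for small $w\in N$, such that
$$
F\big(\Lambda,w+\Theta(\Lambda,w)\big)\in\mathcal BN,\qquad\Theta(\Lambda,0)=0,\qquad\partial_w\Theta(\Lambda_0,0)=0.
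$$
This value of $F$ annihilates $Z$, and it is zero as soon as it annihilates $N$.

For $w\in\Sigma$ the function
$$
\Psi(\Lambda,\rho,w)=\rho^{-1}\dual{F(\Lambda,\rho w+\Theta(\Lambda,\rho w))}{w}
$$
is smooth across $\rho=0$. Using $(2)$ we find $\Psi(\Lambda_0,0,w)=0$ and $\partial_\Lambda\Psi(\Lambda_0,0,w)=-1$. As $\Sigma$ is compact, the equation $\Psi=0$ defines a smooth function $\Lambda(\rho,w)=\Lambda_0+O(\rho)$. Set
$$
V(\rho,w)=\rho w+\Theta(\Lambda(\rho,w),\rho w)=\rho w+O(\rho^2).
$$
Then $2K(V)=\rho^2(1+O(\rho))$, so the equation $2K(V)=\varepsilon^2$ defines a smooth function $\rho(\varepsilon,w)=\varepsilon+O(\varepsilon^2)$.

Let $w_\varepsilon$ minimize $E(V(\rho(\varepsilon,w),w))$ over $\Sigma$. The derivative of $V(\rho(\varepsilon,w),w)$ at $w_\varepsilon$ in a tangent direction $h$ has the form $\rho h+cw_\varepsilon+z$, with $c\in\RR$ and $z\in Z$. It is annihilated by $E'(V)$ and by $K'(V)$, hence by $F$. But $F$ annihilates $z$, and also $w_\varepsilon$ because $\Psi=0$. It therefore annihilates $h$, and so all of $N$. Thus $F=0$.

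If $\dim N=1$ we keep $w\in\Sigma$ fixed and obtain a smooth curve. If $F$ is analytic, the set of $(\Lambda,w)$ with $w\ne0$ and $F(\Lambda,w+\Theta(\Lambda,w))=0$ is semianalytic, and we have just shown that $(\Lambda_0,0)$ is in its closure. The curve selection lemma \cite{Lo} provides the arc.
\end{proof}

\subsection{The Rayleigh wave}
Consider a half-space with inward unit normal $e_n$ and depth variable $z>0$, and a unit tangent vector $\xi$. With the field $h=(ia(z)\xi+b(z)e_n)e^{i\xi\cdot x}$ we associate the stresses
$$
\tau=a'+b,\qquad\sigma_2=\lambda(b'-a),\qquad\sigma_1=\sigma_2-2a,\qquad\sigma_3=\sigma_2+2b'.
$$
The equation $\dv\sigma(h)+\zeta h=0$ reads
\begin{equation}\label{ode}
\tau'+\sigma_1+\zeta a=0,\qquad\sigma_3'-\tau+\zeta b=0,
\end{equation}
and the traction vanishes when $\tau(0)=\sigma_3(0)=0$. For $0<\zeta<1$ put
$$
s=\sqrt{1-\zeta},\qquad p=\sqrt{1-\gamma\zeta},\qquad\eta=1-\zeta/2,\qquad\mathcal D(\zeta)=\eta^2-ps.
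$$
Note that $p>s$ and $s^2=2\eta-1$. The bounded solutions of \eqref{ode} are
$$
(a,b)=C_1(1,-p)e^{-pz}+C_2(-s,1)e^{-sz},
$$
and for them $\tau(0)=2(\eta C_2-pC_1)$ and $\sigma_3(0)=2(\eta C_1-sC_2)$. A nonzero traction-free solution thus exists exactly when $\mathcal D(\zeta)=0$, which is Rayleigh's equation \cite{Ray}. We have
\begin{equation}\label{cubic}
16(\eta^2+ps)\mathcal D(\zeta)=\zeta\,\mathcal P(\zeta),\qquad\mathcal P(\zeta)=\zeta^3-8\zeta^2+24\zeta-16+16\gamma(1-\zeta).
\end{equation}
The cubic $\mathcal P$ is concave on $[0,1]$, with $\mathcal P(0)<0<\mathcal P(1)$. Hence $\mathcal D$ has a single zero $\zeta_R=c_R^2$ in $(0,1)$, and $\mathcal D'(\zeta_R)>0$.

In the rest of this subsection $\zeta=\zeta_R$, so that $ps=\eta^2$. The Rayleigh profile is
\begin{equation}\label{ab}
a=e^{-pz}-\eta e^{-sz},\qquad b=-pe^{-pz}+\frac\eta se^{-sz}.
\end{equation}
We introduce the density
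$$
\ell=2a^2+2b'^2+\tau^2+\lambda(b'-a)^2-\zeta_R(a^2+b^2)
$$
and three elementary integrals, which depend only on $\lambda$:
\begin{equation}\label{I}
\begin{gathered}
I_0=\int_0^\infty(a^2+b^2)\,dz,\qquad I_2=\int_0^\infty(-z\ell-2\sigma_2b)\,dz,\\
I_1=\int_0^\infty\big(-z\ell-2\sigma_1(za+b)+2\tau(a+zb)\big)\,dz.
\end{gathered}
\end{equation}

\begin{lemma}\label{sign}
We have $\int_0^\infty\ell\,dz=0$ and
$$
I_2=-(1+\eta)\,s\,(p-s)<0.
$$
\end{lemma}
\begin{proof}
The equations \eqref{ode} give $\ell=(\tau a+\sigma_3b)'$. This proves the first claim and shows that $-\int z\ell=\int(\tau a+\sigma_3b)$. From \eqref{ab} we get
$$
\tau=2p(e^{-sz}-e^{-pz}),\qquad\sigma_3=-2\eta(e^{-sz}-e^{-pz}),\qquad\sigma_2=-2(p^2-\eta)e^{-pz},
$$
and $pa-\eta b=-p(1+\eta)(e^{-sz}-e^{-pz})$. Consequently
$$
\int_0^\infty(\tau a+\sigma_3b)\,dz=-2p(1+\eta)\int_0^\infty(e^{-sz}-e^{-pz})^2dz=-\frac{(1+\eta)(p-s)^2}{s(p+s)}.
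$$
On the other hand,
$$
\int_0^\infty e^{-pz}b\,dz=-\frac12+\frac{\eta}{s(p+s)}=\frac{1-\eta^2}{2s(p+s)}.
$$
It follows that
$$
I_2=-\frac{1+\eta}{s(p+s)}\Big[(p-s)^2-2(1-\eta)(p^2-\eta)\Big].
$$
By the relations $ps=\eta^2$ and $s^2=2\eta-1$, the bracket is equal to
$$
(2\eta-1)p^2+s^2+2\eta-4\eta^2=s^2p^2-(2\eta-1)^2=s^2(p^2-s^2).
$$
This gives the stated value.
\end{proof}

We can now define $\kappa_*$ as the least nonnegative number such that
\begin{equation}\label{kappa}
I_1+\zeta_RI_0\sqrt\kappa+I_2\,\kappa<0\qquad\forall\,\kappa>\kappa_*.
\end{equation}
As an illustration, $\lambda=1$ gives $\zeta_R\approx0.845$, $I_0\approx1.241$, $I_1\approx4.015$ and $I_2\approx-0.282$. These numerical values are not used in the proofs.

\subsection{Elliptic theory}
Consider a strongly elliptic second order system on $\overline B$ with a first order boundary operator, both with smooth coefficients. The \emph{complementing condition} requires that, at each boundary point, the half-space problem for the frozen principal parts has no nonzero bounded solution $e^{i\xi\cdot x}H(z)$ with $\xi\ne0$ tangent. We use two classical consequences of this condition; see \cite{ADN}, \cite[Section 20.1]{Ho} and \cite[Chapter 6]{Mo}.
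\begin{enumerate}
\item[(E1)] The problem defines a Fredholm operator from $X$ to $Y$. Its kernel consists of smooth fields, and its range is the $L^2$-orthogonal of a finite-dimensional space of smooth pairs.
\item[(E2)] A solution in $X$ of a smooth nonlinear problem belongs to $C^\infty(\overline B)$ if the linearization at this solution is strongly elliptic and satisfies the complementing condition.
\end{enumerate}
Both hypotheses are stable under uniformly small changes of the coefficients. We apply these facts to the operator
$$
\mathcal A_\Lambda h=\big(-\dv\sigma(h)+\Lambda L^2h,\ \sigma(h)\nu\big),
$$
which satisfies the Green formula
\begin{equation}\label{green}
\dual{\mathcal A_\Lambda h}{\tilde h}=Q(h,\tilde h)-\Lambda\langle Lh,L\tilde h\rangle=\dual{\mathcal A_\Lambda\tilde h}{h}.
\end{equation}

\begin{definition}
If $d=3$, a number $\Lambda$ is admissible when $0\le\Lambda<\zeta_R$. If $B$ is the unit disc, it is admissible when $0\le\Lambda<1$ and $\Lambda\neq\zeta_R$.
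\end{definition}

\begin{lemma}\label{fred}
Let $\Lambda$ be admissible. Then $\mathcal A_\Lambda:X\to Y$ is strongly elliptic and satisfies the complementing condition. Its kernel is finite-dimensional and its range is the annihilator of its kernel. The last two properties also hold for $\mathcal A_\Lambda:X_m\to Y_m$.
\end{lemma}
\begin{proof}
The interior symbol is $(|\xi|^2-\Lambda(Jx\cdot\xi)^2)I+(\lambda+1)\xi\otimes\xi$. It is positive definite because $\Lambda<1$, $|Jx|\le1$ and $\lambda>-1$.

At a boundary point $Jx$ is tangent. For a unit tangent vector $\xi$, the frozen problem is therefore $\dv\sigma(h)+\zeta h=0$ with zero traction, where $\zeta=\Lambda(Jx\cdot\xi)^2$. Admissibility gives $\zeta\in[0,1)\setminus\{\zeta_R\}$; for the disc we use here that $\zeta=\Lambda$. If $\zeta=0$, bounded solutions decay in $z$, and an integration by parts gives $e(h)=0$, so $h=0$. If $\zeta>0$, the components along $\xi$ and $e_n$ vanish because $\mathcal D(\zeta)\ne0$. When $d=3$ the remaining component solves $H''=s^2H$ with $H'(0)=0$, so it vanishes too. Thus (E1) applies.

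Let $(k,k_\partial)$ be a smooth pair orthogonal to the range. By \eqref{green},
$$
\dual{\mathcal A_\Lambda k}{h}+\int_{\partial B}\sigma(h)\nu\cdot(k_\partial-k)=0\qquad\forall\,h\in X.
$$
Compactly supported fields $h$ show that $k$ solves the interior equation. The traces of $h$ and $\sigma(h)\nu$ can be prescribed independently, so $\sigma(k)\nu=0$ and $k_\partial=k$ on $\partial B$. Conversely, \eqref{green} shows that the kernel annihilates the range. This identifies the range in $Y$.

Finally, let $(f,g)\in Y_m$ annihilate the kernel in $X_m$. The average of any element of the full kernel over the group generated by $T_{2\pi/m}$ and $\mathcal S$ belongs to the kernel in $X_m$, up to a multiple of $e_3$. Hence $(f,g)$ annihilates the full kernel and has a preimage in $X$. Averaging this preimage and subtracting its mean gives one in $X_m$.
\end{proof}

\section{Slow precessions}
A free symmetric rigid body can precess uniformly. We show here that this motion persists for an elastic body, and that it strains the body periodically. The effect of elasticity on precession was analyzed at the linear level by Love \cite{Lov}. Our proof uses the classical reduction of the traction problem to $SO(3)$; see \cite{CMW}, and \cite{BS} for rigidly rotating bodies. This section is not needed for Theorem \ref{T1}.

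\begin{proposition}\label{slow}
Let $W$ satisfy \eqref{H} and let $B\subset\RR^3$ be a solid of revolution whose principal moments of inertia are not all equal. Then \eqref{E} has smooth non-rigid time-periodic solutions with arbitrarily small strain.
\end{proposition}
\begin{proof}
Put the center of mass at the origin. The numbers $M_1=\int_Bx_1^2$ and $M_3=\int_Bx_3^2$ are distinct, so we can fix a rational number $q$ such that
$$
c_0=\frac{2qM_1}{M_1-M_3}\in(0,1).
$$
In \eqref{P} we take $\Omega=\varepsilon q$, $\omega=\varepsilon(1-q)$ and $\phi=U(\Id+v)$, where $U\in SO(3)$ and $v\in X$ is $L^2$-orthogonal to $\mathcal R$. Write $J_U=U^TJU$, and let $\partial_\theta=L+J$ be the angular derivative of the Cartesian components. Then \eqref{P} is the Euler--Lagrange equation of
$$
\mathcal I(\phi)=\int_BW(\nabla\phi)-\frac{\varepsilon^2}2\|(q\partial_\theta-J)\phi\|^2.
$$
It is the case $\varrho=0$ of the system
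$$
-\dv DW(I+\nabla v)+\varepsilon^2(q\partial_\theta-J_U)^2(\Id+v)=\varrho,\qquad DW(I+\nabla v)\nu=0,\qquad\varrho\in\mathcal R.
$$
By Lemma \ref{fred} with $\Lambda=0$ and the implicit function theorem, this system has a unique small solution $(v,\varrho)$. It is smooth in $(\varepsilon^2,U)$, and $v=\varepsilon^2v_1(U)+O(\varepsilon^4)$.

By uniqueness, the value of $\mathcal I$ at this solution is unchanged when $U$ is multiplied on either side by a rotation $e^{\theta J}$. It is thus a function of $c=e_3\cdot Ue_3$, which is smooth for $|c|<1$. We have
\begin{align*}
-2\varepsilon^{-2}\mathcal I&=\|(qe_3-U^Te_3)\times x\|^2+O(\varepsilon^2)\\
&=(M_1+M_3)(1+q^2-2qc)+(M_1-M_3)(q-c)^2+O(\varepsilon^2),
\end{align*}
and this expansion can be differentiated. The leading term has a nondegenerate critical point at $c_0$. Hence the reduced function has critical points $U_\varepsilon\to U_0$, with $e_3\cdot U_0e_3=c_0$.

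At such a point $\langle\varrho,A(\Id+v)\rangle=0$ for every skew-symmetric $A$, since the variations of $v$ are orthogonal to $\varrho$. Integrating the system over $B$ gives $\int_B\varrho=0$. So $\varrho=Ax$ with $\langle Ax,A(x+v)\rangle=0$, and this forces $A=0$ because $v$ is small. We have obtained a solution of \eqref{P}. It is smooth by (E2), and the motion is periodic because $q$ is rational.

Suppose that the motion is rigid along a sequence $\varepsilon\to0$. Proposition \ref{prof} gives $\sym((I+\nabla v)^T\nabla Lv)=0$, and in the limit $e(Lv_1)=0$ at $U=U_0$. Now
$$
\dv\sigma(v_1)=Mx,\qquad M=q^2J^2-2qJ_{U_0}J+J_{U_0}^2.
$$
Applying $L$, which commutes with $\dv\sigma$, we find $MJ=JM$ and hence $JMe_3=0$. However, $Me_3=c_0U_0^Te_3-e_3$ is not parallel to $e_3$, since $0<c_0<1$. This contradiction ends the proof.
\end{proof}

\section{General statement}
The following theorem reduces the construction of free vibrations to a question of linear elasticity. In three dimensions and in the original units, its hypothesis reads $\Omega_0R<c_R$.

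\begin{theorem}\label{T2}
Let $W$ satisfy \eqref{H}, and let $B$ be a solid of revolution in $\RR^3$ or the unit disc. Suppose that $B$ has a normal mode of order $m\ge2$ and angular velocity $\Omega_0$, with $\Omega_0^2$ admissible. Let $N$ be the kernel of $\mathcal A_{\Omega_0^2}$ in $X_m$.
\begin{enumerate}
\item For every small $\varepsilon>0$, the system \eqref{E} has a solution of the form \eqref{ans} with $\omega=0$, where $\phi$ is an $m$-fold symmetric $C^\infty$ embedding of $\overline B$ and
$$
\Omega=\Omega_0+O(\varepsilon),\qquad\|\phi-\Id-\varepsilon w_\varepsilon\|_X=O(\varepsilon^2),\qquad w_\varepsilon\in N,\quad\|Lw_\varepsilon\|=1.
$$
This solution is non-rigid and has period $2\pi/(m\Omega)$.
\item There is a second family of smooth non-rigid solutions \eqref{ans}, with the same expansions and $\omega=O(\varepsilon^2)$, whose linear and angular momenta vanish.
\item If $W$ is analytic near $I$, or if $\dim N=1$, there are smooth non-rigid time-periodic solutions \eqref{ans} with zero linear and angular momenta and with $(\Omega,\omega,\phi)$ arbitrarily close to $(\Omega_0,0,\Id)$.
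\end{enumerate}
\end{theorem}

\noindent$\bullet$ {\bf Outline of the proof.} In Section 7 we write the two problems, with zero spin and with zero angular momentum, as gradient equations with the same linearization. In Section 8 we check the spectral assumptions of Proposition \ref{bif} and exhibit admissible modes in three dimensions. The conclusions are drawn in Section 9.

\section{Structure of the functional}
For $\phi=\Id+v$ with $v$ small in $X_m$, we impose $\omega=\Omega\,\vartheta(v)$, with one of the two choices
\begin{equation}\label{theta}
\vartheta(v)=0\qquad\hbox{or}\qquad\vartheta(v)=\frac{\langle J\phi,L\phi\rangle}{\|J\phi\|^2}=\frac{\langle Jv,Lv\rangle}{\|J\phi\|^2}.
\end{equation}
The last equality holds because $L$ is skew-symmetric and annihilates $x$ and $Jx$. In both cases $\vartheta$ is analytic and $\vartheta(v)=O(\|v\|_X^2)$. With $\Lambda=\Omega^2$, the system \eqref{P} becomes $F(\Lambda,v)=0$, where
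$$
F(\Lambda,v)=\Big(-\dv DW(\nabla\phi)+\Lambda\big(L-\vartheta(v)J\big)^2\phi,\ \ DW(\nabla\phi)\nu\Big).
$$

\begin{proposition}\label{reg}
For either choice in \eqref{theta} the following holds.
\begin{enumerate}
\item $F$ is smooth from a neighborhood of $\RR\times\{0\}$ in $\RR\times X_m$ to $Y_m$, and it is analytic if $W$ is. Moreover $F(\Lambda,0)=0$ and $\partial_vF(\Lambda,0)=\mathcal A_\Lambda$.
\item We have $\dual{F(\Lambda,v)}{h}=E'(v)h-\Lambda K'(v)h$, with
$$
E(v)=\int_BW(\nabla\phi),\qquad K(v)=\frac12\big\|(L-\vartheta(v)J)\phi\big\|^2=\frac12\|Lv\|^2+O(\|v\|_X^3).
$$
\end{enumerate}
\end{proposition}
\begin{proof}
${\bf(1)}$ Composition with a smooth function is a smooth operation on the Banach algebra $C^{3/2}(\overline B)$. If the function is analytic, its power series converges in this algebra for small arguments. We apply this to $\nabla v\mapsto DW(I+\nabla v)$ and obtain the regularity of $F$ with values in $Y$.

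The elastic terms and the operator $(L-\vartheta J)^2$ commute with $T_{2\pi/m}$ and $\mathcal S$, so $F(\Lambda,v)$ is $m$-fold symmetric. For any $h\in X$, an integration by parts gives
\begin{equation}\label{weak}
\dual{F(\Lambda,v)}{h}=\int_BDW(\nabla\phi):\nabla h-\Lambda\big\langle(L-\vartheta J)\phi,(L-\vartheta J)h\big\rangle.
\end{equation}
This vanishes for $h=e_3$, and therefore $F(\Lambda,v)\in Y_m$. The value and the derivative at $v=0$ follow from $L\,\Id=0$ and $\vartheta(v)=O(\|v\|_X^2)$.

${\bf(2)}$ For the first choice the identity is \eqref{weak}. For the second one, $\vartheta(v)$ minimizes $c\mapsto\|(L-cJ)\phi\|^2$. Its variation thus makes no contribution to $K'(v)$, and \eqref{weak} applies again.
\end{proof}

\section{Spectral study}
\subsection{Kernel and transversality}
\begin{proposition}\label{ker}
Under the assumptions of Theorem \ref{T2}, the map $F$ satisfies the hypotheses of Proposition \ref{bif} with $\mathcal X=X_m$, $\mathcal Y=Y_m$ and $\Lambda_0=\Omega_0^2$. In addition, there is $c>0$ such that
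\begin{equation}\label{low}
\|e(Lw)\|_{L^\infty}\ge c\|w\|_X\qquad\forall\,w\in N.
\end{equation}
\end{proposition}
\begin{proof}
The first hypothesis is Proposition \ref{reg}. The given normal mode belongs to $N$, because $L^2=-m^2$ on $V_m$. The rest of the second hypothesis is Lemma \ref{fred}. By \eqref{green}, every $w\in N$ satisfies $Q(w)=\Lambda_0\|Lw\|^2$. Lemma \ref{rigid} then shows that $w\mapsto e(Lw)$ is injective on the finite-dimensional space $N$. This gives \eqref{low}, and also the positivity of $K''(0)[w,w]=\|Lw\|^2$.
\end{proof}

\subsection{Modes slower than the Rayleigh wave}
Here $d=3$. For $m\geq2$ we define $\Omega_m\geq0$ by
\begin{equation}\label{min}
\Omega_m^2=\min_{v\in V_m\setminus\{0\}}\frac{Q(v)}{m^2\|v\|^2}.
\end{equation}
The minimum is attained, by Korn's inequality and the Rellich theorem, and it is positive since $V_m\cap\mathcal R=\{0\}$. The projection onto $V_m$ is
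$$
\Pi_m=\frac1{2\pi}\int_0^{2\pi}\cos(m\theta)\,T_\theta(1+\mathcal S)\,d\theta.
$$
It is symmetric for both $Q$ and the $L^2$ product. The Euler--Lagrange equation of \eqref{min} therefore holds against all test fields in $H^1(B)$, and a minimizer is a normal mode with angular velocity $\Omega_m$. Our task is to find trial fields showing that $\Omega_m^2<\zeta_R$.

Curvature corrections to the Rayleigh speed are a classical subject; see Gregory \cite{Gr} and Hansen \cite{Ha}. Variational arguments for guided waves below that speed appear in \cite{BDJ}. We give a direct proof of the bound that we need.

\begin{proposition}\label{sub}
The following assertions hold.
\begin{enumerate}
\item If the meridian has curvature $\kappa>0$ at a rim, then as $m\to\infty$
$$
\Omega_m^2\le\zeta_R+\frac{I_1+\zeta_RI_0\sqrt\kappa+I_2\kappa}{I_0\,m}+O(m^{-3/2}).
$$
In particular, if $\kappa>\kappa_*$ then $\Omega_m^2<\zeta_R$ for all large $m$.
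\item For the spheroid $r^2+x_3^2/\delta^2<1$ we have $\Omega_2^2\le7\delta^2$, and this is less than $\zeta_R$ when $\delta\le1/4$.
\item For the inner shells of thickness $\delta$ along a fixed closed surface of revolution, we have $\limsup_{\delta\to0}\Omega_m^2\le C/m^2$, with $C$ independent of $m$.
\end{enumerate}
\end{proposition}
\begin{proof}
We begin with an exact formula for the strain near the boundary. Write $x=x'+ne_n(x')$, where $x'\in\partial B$, $e_n=-\nu$ and $n\geq0$ is small. Let $\mathcal K=d\nu$ be the shape operator and put $\mathcal M=(I-n\mathcal K)^{-1}$. The volume element is $\det(I-n\mathcal K)\,dn\,dx'$. Given a function $\psi$ on $\partial B$, with intrinsic gradient $\nabla\psi$ and Hessian $\nabla^2\psi$, consider
$$
v=\alpha(n)\nabla\psi+\beta(n)\psi\,e_n.
$$
By the Gauss--Weingarten formulas, the derivative of $v$ with respect to $x'$ in a tangent direction $\xi$ is
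$$
(\alpha\nabla^2\psi-\beta\psi\mathcal K)\xi+\big((\alpha\mathcal K+\beta)\nabla\psi\cdot\xi\big)e_n,
$$
while that of $x$ is $(I-n\mathcal K)\xi$. The tangential, mixed and normal parts of $e(v)$ are therefore
\begin{equation}\label{strain}
\begin{gathered}
e_{TT}=\sym\big[(\alpha\nabla^2\psi-\beta\psi\mathcal K)\mathcal M\big],\\
2e_{Tn}=\alpha'\nabla\psi+\mathcal M(\alpha\mathcal K+\beta)\nabla\psi,\qquad e_{nn}=\beta'\psi.
\end{gathered}
\end{equation}
The integrand of $Q(v)$ is $2|e_{TT}|^2+2e_{nn}^2+|2e_{Tn}|^2+\lambda(\tr e_{TT}+e_{nn})^2$.

\medskip
${\bf(1)}$ \emph{Choice of $\psi$.} Let $u$ be the arc length along the meridian, measured from the rim. The metric of $\partial B$ is $du^2+r(u)^2d\theta^2$, and
$$
r(u)=1-\frac\kappa2u^2+O(u^3),\qquad\mathcal K=e_\theta\otimes e_\theta+\kappa\,e_u\otimes e_u+O(u).
$$
Fix a cut-off function $\chi$ with small support and equal to one near zero. We set
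$$
\psi=f(u)\cos m\theta,\qquad f(u)=c_m\chi(u)e^{-m\sqrt\kappa\,u^2/2},\qquad k^2=m^2+m\sqrt\kappa,
$$
where $c_m$ normalizes $\psi$ in $L^2(\partial B)$. The function $u^if^{(j)}$ has $L^2$ norm $O(m^{(j-i)/2})$, and $-f''+m^2\kappa u^2f=m\sqrt\kappa f$ up to an exponentially small error. Since
$$
-\Delta\psi=\Big(-f''-\frac{r'}rf'+m^2\big(1+\kappa u^2+O(u^3)\big)f\Big)\cos m\theta,
$$
we obtain $\|(\Delta+k^2)\psi\|_{L^2(\partial B)}=O(m^{1/2})$.

Put $G=\nabla\psi/k$ and $H=\nabla^2\psi/k^2$. Bochner's identity on a closed surface states that $\int|\nabla^2\psi|^2=\int(\Delta\psi)^2-\int\det\mathcal K\,|\nabla\psi|^2$. With norms and errors measured in $L^2(\partial B)$, we deduce that
\begin{equation}\label{fine}
\tr H=-\psi+O(m^{-3/2}),\qquad\|G\|^2=1+O(m^{-3/2}),\qquad\|H\|^2=1+O(m^{-3/2}).
\end{equation}
Direct differentiation also gives
\begin{equation}\label{rough}
G=-f\sin m\theta\;e_\theta+O(m^{-1/2}),\qquad H=-\psi\,e_\theta\otimes e_\theta+O(m^{-1/2}).
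\end{equation}

\emph{The trial field.} With $z=kn$ and the Rayleigh profile \eqref{ab}, we take
$$
v=\chi(n)\big(a(z)G+b(z)\psi\,e_n\big)\in V_m.
$$
The cut-off in $n$ produces only exponentially small errors. By \eqref{strain},
\begin{align*}
k^{-1}e_{TT}&=aH+k^{-1}\big(za\sym(H\mathcal K)-b\psi\mathcal K\big)+O(k^{-2}),\\
2k^{-1}e_{Tn}&=\tau G+k^{-1}(a+zb)\mathcal KG+O(k^{-2}),\\
k^{-1}e_{nn}&=b'\psi+O(k^{-2}),
\end{align*}
with errors in $L^2(dz\,dx')$. The volume element is
$$
k^{-1}\big(1-k^{-1}z\tr\mathcal K+O(k^{-2}z^2)\big)\,dz\,dx'.
$$
We now expand $k^{-1}\big(Q(v)-\zeta_Rk^2\|v\|^2\big)$ in powers of $k^{-1}$. The term of order zero is
$$
\iint\Big(2a^2|H|^2+2b'^2\psi^2+\tau^2|G|^2+\lambda(a\tr H+b'\psi)^2-\zeta_R\big(a^2|G|^2+b^2\psi^2\big)\Big)dz\,dx'.
$$
By \eqref{fine} and Lemma \ref{sign}, it equals $\int_0^\infty\ell\,dz+O(m^{-3/2})=O(m^{-3/2})$.

In the coefficient of $k^{-1}$ we may use \eqref{rough} and freeze the principal curvatures at the rim, at the cost of an error $O(m^{-1/2})$. The volume element contributes $-(1+\kappa)\int z\ell$. The leading tangential stress is $\psi(\sigma_1\,e_\theta\otimes e_\theta+\sigma_2\,e_u\otimes e_u)$, and the correction to the tangential strain is
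$$
-\psi\big((za+b)\,e_\theta\otimes e_\theta+\kappa b\,e_u\otimes e_u\big).
$$
Together they contribute $-2\int\sigma_1(za+b)-2\kappa\int\sigma_2b$. The mixed strain contributes $2\int\tau(a+zb)$. By \eqref{I}, the sum of these contributions is $I_1+\kappa I_2$. Hence
$$
Q(v)-\zeta_Rk^2\|v\|^2=I_1+\kappa I_2+O(m^{-1/2}),\qquad k\|v\|^2=I_0+O(m^{-1}).
$$
Dividing by $m^2\|v\|^2$ and using $k^2=m^2+m\sqrt\kappa$ gives the stated bound. The last claim follows from \eqref{kappa}.

\medskip
${\bf(2)}$ Take $v=(-2x_1x_3,\,2x_2x_3,\,x_1^2-x_2^2)\in V_2$. Its strain is $\mathrm{diag}(-2x_3,2x_3,0)$, so
$$
Q(v)=16\int_Bx_3^2=\frac{16}5\delta^2|B|,\qquad\|v\|^2\ge\frac12\int_Br^4=\frac4{35}|B|.
$$
Thus $\Omega_2^2\le7\delta^2$. Since $\gamma<3/4$, we have $\mathcal P(\zeta)<\zeta^3-8\zeta^2+12\zeta-4$ on $(0,1)$. The right-hand side is negative at $\zeta=7/16$, and therefore $\zeta_R>7/16$.

\medskip
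${\bf(3)}$ The shell is the set $0<n<\delta$. Let $\psi=f(u)\cos m\theta$, with a fixed smooth $f\neq0$ supported away from the axis, and take $\alpha=-n$ and $\beta=1$. Then \eqref{strain} gives $e_{Tn}=0$, $e_{nn}=0$ and, for fixed $m$, $e_{TT}=-\psi\mathcal K+O(\delta)$. It follows that
$$
\limsup_{\delta\to0}\frac{Q(v)}{\|v\|^2}\le\max\big(2|\mathcal K|^2+\lambda(\tr\mathcal K)^2\big),
$$
and the proof is complete.
\end{proof}

\section{Existence of the vibrations}
\begin{proof}[Proof of Theorem \ref{T2}]
By Proposition \ref{ker} we may apply Proposition \ref{bif}, with either choice in \eqref{theta}. We obtain zeros $(\Lambda,v)$ of $F$ with the required expansions, and we set
$$
\Omega=\sqrt\Lambda,\qquad\omega=\Omega\,\vartheta(v),\qquad\phi=\Id+v.
$$
By Proposition \ref{prof}, the motion \eqref{ans} solves \eqref{E}. With the first choice it has period $2\pi/(m\Omega)$. With the second choice both momenta vanish and $\omega=O(\varepsilon^2)$.

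Once $\Omega$ and $\omega$ are fixed, \eqref{P} is a local boundary value problem. The principal coefficients of its linearization at $\phi$ are uniformly close to those of $\mathcal A_{\Omega_0^2}$. Lemma \ref{fred} and (E2) then give $\phi\in C^\infty(\overline B)$. The inner distance of $B$ is comparable to the Euclidean one, so the Lipschitz constant of $v$ is less than one for small $\varepsilon$, and $\phi$ is an orientation preserving embedding.

All these solutions satisfy $v=w+o(\|w\|_X)$ with $w\in N\setminus\{0\}$. Hence, uniformly on $B$,
$$
\sym(\nabla\phi^T\nabla L\phi)=e(Lw)+o(\|w\|_X).
$$
This is not identically zero by \eqref{low}, so the motion is non-rigid. We have proved $(1)$ and $(2)$.

For $(3)$ we make the second choice in \eqref{theta} and use the arc given by Proposition \ref{bif}. The preceding arguments apply along this arc. The ratio $\omega/\Omega=\vartheta(v)$ is continuous on it and tends to zero at the bifurcation point. On any initial piece of the arc it is therefore either identically zero or nonconstant. In both cases it takes a rational value at some point with $v\neq0$, and the corresponding motion is periodic.
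\end{proof}

The first three cases of Theorem \ref{T1} now follow from Theorem \ref{T2} with $\Omega_0=\Omega_m$ and from Proposition \ref{sub}. In the first case there are infinitely many distinct bifurcation points. Indeed, the kernel of $\mathcal A_\Lambda$ in $X$ is finite-dimensional for $\Lambda<\zeta_R$, so only finitely many of the $\Omega_m^2$ can share one such value.

\section{The planar case}
For the disc the surface waves are slightly faster than the Rayleigh wave. This does no harm, because the boundary has a single tangent direction and the complementing condition fails only at $\Lambda=\zeta_R$. The next proposition, combined with Theorem \ref{T2}, proves the last case of Theorem \ref{T1}. It also shows that the solutions form a smooth curve, and that part $(3)$ of Theorem \ref{T2} applies without analyticity.

\begin{proposition}
Let $B$ be the unit disc. There is $c_1>0$ such that, for every large $m$, the disc has a normal mode of order $m$ whose squared angular velocity is
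$$
\Lambda_m=\zeta_R+\frac{c_1}m+O(m^{-2}).
$$
The number $\Lambda_m$ is admissible, and the kernel of $\mathcal A_{\Lambda_m}$ in $X_m$ is one-dimensional.
\end{proposition}
\begin{proof}
Let $n\ge2$ and $0<\Lambda<1$, and evaluate $p,s,\eta$ at $\zeta=\Lambda$. Let $h\in V_n$ be a smooth solution of $\dv\sigma(h)+n^2\Lambda h=0$. With $\nabla^\perp=(-\partial_2,\partial_1)$ we have
$$
\dv\sigma(h)=\gamma^{-1}\nabla\dv h+\nabla^\perp\curl h.
$$
The functions $\dv h$ and $\curl h$ thus solve Helmholtz equations and determine $h$. It follows that
$$
h=C_1\nabla\Big(\frac{J_n(n\sqrt{\gamma\Lambda}\,r)}{J_n(n\sqrt{\gamma\Lambda})}\cos n\theta\Big)+C_2\nabla^\perp\Big(\frac{J_n(n\sqrt\Lambda\,r)}{J_n(n\sqrt\Lambda)}\sin n\theta\Big),
$$
where the Bessel function $J_n$ is positive on $(0,n]$. Conversely, each $(C_1,C_2)\neq0$ gives a nonzero solution.

Let $P_n$ and $S_n$ be the values of $xJ_n'(x)/J_n(x)$ at $x=n\sqrt{\gamma\Lambda}$ and $x=n\sqrt\Lambda$. By Bessel's equation, the traction at $r=1$ has components
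\begin{align*}
\sigma_{rr}&=2\big[(n^2\eta-P_n)C_1-n(S_n-1)C_2\big]\cos n\theta,\\
\sigma_{r\theta}&=2\big[-n(P_n-1)C_1+(n^2\eta-S_n)C_2\big]\sin n\theta.
\end{align*}
The dispersion relation is therefore
$$
\mathcal D_n(\Lambda)=\Big(\eta-\frac{P_n}{n^2}\Big)\Big(\eta-\frac{S_n}{n^2}\Big)-\frac{(P_n-1)(S_n-1)}{n^2}=0.
$$
Debye's expansions \cite[Section 10.19(ii)]{NIST} give complete asymptotic series for $P_n$ and $S_n$, locally uniformly for $\Lambda\in(0,1)$. They begin with
$$
P_n=np+\frac{\gamma\Lambda}{2p^2}+O(n^{-1}),\qquad S_n=ns+\frac{\Lambda}{2s^2}+O(n^{-1}).
$$
They can be differentiated in $\Lambda$, because $P=xJ_n'/J_n$ solves the Riccati equation $xP'=n^2-x^2-P^2$. Consequently, in the $C^1$ topology near $\zeta_R$,
$$
\mathcal D_n=\mathcal D+\frac{\mathcal E}{n}+O(n^{-2}),\qquad\mathcal E(\Lambda)=\frac\Lambda2\Big(p+s-\frac p{s^2}-\frac{\gamma s}{p^2}\Big).
$$

We claim that $\mathcal E(\zeta_R)<0$. At $\Lambda=\zeta_R$ we have $s(p-s)=\eta^2-s^2=\zeta_R^2/4$, and hence
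$$
1-\gamma=\frac{p^2-s^2}{\zeta_R}=\frac{(p+s)\zeta_R}{4s}.
$$
Since $s<p<1$, we deduce that
$$
p+s-\frac p{s^2}-\frac{\gamma s}{p^2}\le-\frac{p\,\zeta_R}{s^2}+\frac{s(1-\gamma)}{p^2}=\zeta_R\Big(-\frac p{s^2}+\frac{p+s}{4p^2}\Big)<-\frac{\zeta_R}{2p},
$$
as claimed. Recall that $\mathcal D'(\zeta_R)>0$. There is thus a fixed interval around $\zeta_R$ in which, for all large $n$, the function $\mathcal D_n$ has exactly one zero $\Lambda_n$. This zero has the stated expansion, with $c_1=-\mathcal E(\zeta_R)/\mathcal D'(\zeta_R)>0$, and so it is admissible. The traction matrix is nonzero, since $P_n\to\infty$, and the corresponding normal mode is unique up to a factor.

It remains to exclude resonances with the higher harmonics. For large $m$ and all $j\ge2$,
$$
\Lambda_{jm}\le\zeta_R+\frac{c_1}{2m}+O(m^{-2})<\Lambda_m,
$$
so $\mathcal D_{jm}(\Lambda_m)\ne0$. Let $h\in X_m$ belong to the kernel of $\mathcal A_{\Lambda_m}$. Its angular Fourier components have orders $jm$ with $j\geq0$, and each of them lies in the kernel. Those with $j\ge2$ vanish by what precedes, and the one with $j=0$ vanishes by Lemma \ref{rigid}. Hence $h\in V_m$, and the kernel is one-dimensional.
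\end{proof}

\end{document}
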